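\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fD}{\mathfrak D}

\begin{document}

\title[Blow-up rate without symmetry]{Sharp Upper Bound on the Blow-up Rate for the $L^2$-supercritical Schr\"odinger equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing nonlinear Schr\"odinger equation on $\R^N$ with critical index $s_c>0$, and we bound the blow-up rate for data with neither symmetry nor finite variance. Let $\alpha=1-2s_c/\lceil 2s_c\rceil$. If $u$ blows up at time $T$, then $\|\nabla u(t)\|_2\lesssim (T-t)^{-1/(1+\alpha)}$ in mean square over dyadic time intervals. If $2s_c$ is not an integer, this rate can be reached only when the mass concentrates a Dirac measure. For powers $3<p<5$ the estimate is the one that Merle, Rapha\"el and Szeftel proved for radial solutions, and their collapsing rings show that it is sharp in dimensions two and three. The proof uses a localized virial identity whose multiplier is built from the mass density, one scale at a time.
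\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{eq1}
iu_t+\Delta u+|u|^{p-1}u=0,\qquad p>1+\frac4N,
\end{equation}
for $u=u(t,x):\R\times\R^N\to\mathbb C$ and $N\ge1$. The equation is invariant under the scaling $u^\lambda(t,x)=\lambda^{\frac2{p-1}}u(\lambda^2t,\lambda x)$, which has two consequences.
\begin{itemize}
\item[(1)] The $\dot H^{s_c}$-norm is preserved, where $s_c=\frac N2-\frac2{p-1}\in(0,\frac N2)$.
\item[(2)] We have $\|u^\lambda\|_2^2=\lambda^{-2s_c}\|u\|_2^2$, so the mass scales like a measure of dimension $2s_c$.
\end{itemize}
We prescribe the data
\begin{equation}\label{data}
u(0,x)=u_0\in H^1 .
\end{equation}
If $s_c\le1$, a \emph{solution} means the usual strong solution $u\in C([0,T);H^1)$, which lies locally in time in the $H^1$ Strichartz spaces (see \cite{Caz}). If $s_c>1$, it means a solution in $C([0,T);H^1)\cap L^\infty_{\rm loc}([0,T);L^\infty)$. In both cases $u\in C([0,T);L^{p+1})$, and two quantities are conserved.
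\begin{itemize}
\item[(i)] The energy: $E[u]=\frac12\|\nabla u\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}$.
\item[(ii)] The mass: $M[u]=\|u\|_2^2$.
\end{itemize}

Solutions with $T<\infty$ have been known since the virial arguments of Glassey \cite{Gl} and of Ogawa and Tsutsumi \cite{OT}. When $s_c<1$, the local theory bounds their rate from below by $\|\nabla u(t)\|_2\gtrsim(T-t)^{-(1-s_c)/2}$. Upper bounds are harder. For data with $|x|u_0\in L^2$, Merle observed that the virial identity gives
\begin{equation}\label{merle}
\int_0^T(T-t)\|\nabla u(t)\|_2^2\,dt<\infty
\end{equation}
(see the introduction of \cite{MRS}). This corresponds to the rate $(T-t)^{-1}$. For \emph{radial} data with $N\ge2$, $0<s_c<1$ and $p<5$, Merle, Rapha\"el and Szeftel \cite[Theorem 1.1]{MRS} gained a power:
\begin{equation}\label{mrs}
\int_t^T(T-s)\|\nabla u(s)\|_2^2\,ds\lesssim(T-t)^{\frac{2\alpha_{\rm rad}}{1+\alpha_{\rm rad}}},\qquad
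\alpha_{\rm rad}=\frac{5-p}{(p-1)(N-1)} .
\end{equation}
In the same range they constructed radial $H^1$ solutions with
\begin{equation}\label{ring}
\|\nabla u(t)\|_2\sim(T-t)^{-\frac1{1+\alpha_{\rm rad}}}
\end{equation}
\cite[Theorem 1.2]{MRS}. These are the collapsing rings predicted by Fibich, Gavish and Wang \cite{FGW}. The proof of \eqref{mrs} rests on the radial Sobolev inequality, which confines strong concentration to a small ball around the origin. To our knowledge, no power gain over \eqref{merle} was known without symmetry, even for Schwartz data. One is led to ask how fast a general solution can blow up, and whether it can be faster than the ring.

We use a localized virial argument, as do Guo and Zhu \cite[Section 5]{GZ} for the fractional Hartree equation. There the conservation laws make the main term of the virial identity coercive. Compactness keeps the solution in a fixed ball, so the cut-off errors are small. The resulting monotonicity is then played against an upper bound for the localized virial. Our proof has analogues of the first and the last step. Since a blow-up solution may concentrate on a moving set of any shape, we use, instead of a fixed ball, a multiplier that is computed from $|u(t)|^2$.

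A multiplier depending on the mass was recently introduced by Yang \cite{Y}, and extended by Liu and Yang \cite{LY}, to prove finite-time blow-up without symmetry for $0<s_c\le\frac12$. This is the closest work in method. Their multiplier is made from one-dimensional marginals of $|u|^2$, and their theorems concern the lifespan. For $s_c\le\frac12$ it should also give part (i) below. It does not reach $s_c>\frac12$ (see \cite[Remark 3.3]{LY}), and our construction is different.

Put
\begin{equation}\label{kalpha}
k=\lceil 2s_c\rceil\in\{1,\dots,N\},\qquad \alpha=1-\frac{2s_c}k\in[0,1).
\end{equation}
Our main result is the following.

\begin{theorem}\label{th1}
Let $N\ge1$ and $p>1+\frac4N$. There is $C=C(N,p)$ such that every solution $u$ of \eqref{eq1}--\eqref{data} on a bounded interval $[0,T)$ has the following properties.
\begin{itemize}
\item[(i)] We have
\[
\limsup_{\tau\to0}\ \tau^{\frac2{1+\alpha}}\cdot\frac1\tau\int_{T-2\tau}^{T-\tau}\|\nabla u(t)\|_2^2\,dt\le C\,M[u]^{1+\frac2{k(1+\alpha)}} .
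\]
In particular, $\liminf\limits_{t\to T}(T-t)^{\frac1{1+\alpha}}\|\nabla u(t)\|_2<\infty$.
\item[(ii)] If $2s_c$ is not an integer, then $|u(t)|^2dx$ converges weakly to a finite measure $\nu_T$ as $t\to T$. With $\fm=\max_x\nu_T(\{x\})$,
\[
\limsup_{t\to T}\ (T-t)^{-\frac{2\alpha}{1+\alpha}}\int_t^T(T-s)\|\nabla u(s)\|_2^2\,ds\le C\,M[u]\,\fm^{\frac2{k(1+\alpha)}} .
\]
\item[(iii)] If $N\ge2$ and $3<p<5$, then $\alpha=\alpha_{\rm rad}$, so \eqref{mrs} holds without symmetry. If moreover $N\in\{2,3\}$, the exponents in {\rm(i)} and {\rm(ii)} are optimal.
\end{itemize}
\end{theorem}

\begin{remark}
The exponent has a simple meaning. A unit mass spread along a $k$-dimensional set of diameter $R$ and thickness $\lambda$ has $R^k\lambda^{2s_c-k}\sim1$, that is, $R\sim\lambda^\alpha$. Moving at speed $\lambda^{-1}$, it collapses in time $R\lambda=\lambda^{1+\alpha}$. We prove optimality only in the cases listed in (iii). Elsewhere it would require new blow-up solutions, and for integer $2s_c$ we do not expect $\alpha=0$ to be the final answer. As in \cite{MRS}, the bounds are averaged in time.
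\end{remark}

The plan is as follows. Section 2 contains the virial identity and states the properties of the multiplier. In Section 3, we prove a monotonicity formula for averages of the mass. In Section 4, we construct the multiplier from a matrix flow in the scale variable. The two error terms are estimated in Section 5, and Theorem \ref{th1} is proved in Section 6.

Several of our tools are borrowed. The formula of Section 3 is modelled on Allard's monotonicity formula \cite{All}, and its error term contains a Jones $\beta$-number \cite{J}. Proposition \ref{mult} may be viewed as a quantitative, time-dependent relative of the rank theorems for divergence-free measures \cite{DPR,ADHR}, although we do not use them. The random dyadic grids of Section 5 are those of Nazarov, Treil and Volberg \cite{NTV}.

Finally, we fix some notation. We write $\|\cdot\|_q=\|\cdot\|_{L^q(\R^N)}$, $\la z\ra=(1+|z|^2)^{1/2}$, $E_+=\max(E,0)$ and $\sym X=\frac12(X+X^T)$. For a vector field $a$, $(\nabla a)_{ij}=\partial_ja_i$. A subspace $P\subset\R^N$ is identified with its orthogonal projection, and $\dv_P$, $\Delta_P$ act in the directions of $P$. For a density $\rho$ we put $\rho(B)=\int_B\rho\,dx$.

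\section{Localized virial identity}

Put $\rho=|u|^2$. Define $v$ by $\rho v=2\Im(\bar u\nabla u)$, with $v=0$ where $\rho=0$. Almost everywhere,
\begin{equation}\label{madelung}
4\Re(\nabla u\otimes\nabla\bar u)=\rho\,v\otimes v+4\nabla|u|\otimes\nabla|u| .
\end{equation}
Moreover, $\rho v$ is continuous in time with values in $L^1$, and $\rho_t+\dv(\rho v)=0$.

\begin{lemma}\label{virial}
Let $u$ be a solution on a compact interval $J$, and let $a\in C^1(J;W^{3,\infty})$ be a real vector field. Then $\mathcal M(t)=\int\rho\,v\cdot a\,dx$ satisfies
\begin{align*}
\frac{d\mathcal M}{dt}={}&\int\rho\,v\cdot(\partial_t+v\cdot\nabla)a+4\int\nabla|u|\cdot(\sym\nabla a)\nabla|u|\\
&-\int\rho\,\Delta\dv a-\frac{2(p-1)}{p+1}\int|u|^{p+1}\dv a .
\end{align*}
\end{lemma}

\begin{proof}
This is the local conservation law of momentum, rewritten by \eqref{madelung}. To justify it, mollify the equation in $x$. The nonlinear term becomes $-2\Re\int|u|^{p-1}\bar u\,(2a\cdot\nabla u+u\dv a)$ in the limit. Indeed, if $s_c\le1$, then $\nabla u\in L^2_tL^{p+1}_x$ and $|u|^p\in L^\infty_tL^{(p+1)/p}_x$ on $J$. If $s_c>1$, both factors lie in $L^\infty_tL_x^2$. One integration by parts finishes the proof.
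\end{proof}

The classical choice is $a=x$, for which $\nabla a=I$. The next proposition provides a bounded field with $\sym\nabla a\le I$, up to a small error, which loses only $k-1$ in its divergence wherever the $k$-dimensional density of the mass is large.

\begin{proposition}\label{mult}
(Adapted multiplier) Let $k\in\{1,\dots,N\}$ and $0<\eta<1$. There is $L=L(N,\eta)$ with the following property. Let $u\ne0$ be a solution on a compact interval $J$, let $0<r_1<1$, and assume that
\begin{equation}\label{eps}
\rho(t,B(x,1))\le\epsilon\qquad\text{for all }t\in J,\ x\in\R^N.
\end{equation}
Then there is $a\in C^1(J;W^{3,\infty})$ with $|a|\le1$ such that, for all $t\in J$:
\begin{itemize}
\item[(a)] $-\eta I\le\sym\nabla a\le(1+\eta)I$;
\item[(b)] $\dv a(t,x)\ge N-k+1-\eta$ if $\rho(t,B(x,r))\ge L\epsilon r^k$ for some $r\in[r_1,1]$;
\item[(c)] $\left|\int\rho\,\Delta\dv a\right|\le\eta\|\nabla u\|_2^2$;
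\item[(d)] $\int\rho\,v\cdot(\partial_t+v\cdot\nabla)a\le(1+\eta)\int\rho|v|^2$.
\end{itemize}
\end{proposition}

The proof occupies Sections 3--5. It is essential for the sharp rate that (b) holds with the exact power $r^k$.

\section{Averages of the mass and a monotonicity formula}

Time is fixed in this section, and the constants depend on $N$ and on the kernels involved. We write $r=e^{-\sigma}$ for $\sigma\in\R$, and a prime denotes $\partial_\sigma$. For a kernel $\psi$, put
\[
[\psi](\sigma,x)=r^{-k}\int\psi(z)\rho(y)\,dy,\qquad z=\frac{x-y}r .
\]
Then $r\nabla[\psi]=[\nabla\psi]$ and $[\psi]'=[D\psi]$, where $D\psi=k\psi+z\cdot\nabla\psi$. Let
\[
K_j=\la z\ra^{-2N-2j},\qquad \mu=[K_0],\qquad m=\epsilon+\mu,\qquad\ell=\log\frac m\epsilon\ge0,\qquad\gamma=2N-k\ge1.
\]
From now on, $P$ denotes a $k$-dimensional subspace. Direct differentiation gives $DK_0=2NK_1-\gamma K_0$ and $-\Delta_PK_0=2NDK_1+4N(N+1)|P^\perp z|^2K_2$. Hence
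\begin{equation}\label{pde}
\mu'+\gamma\mu=2N[K_1],\qquad -r^2\Delta_P\mu=\mu''+\gamma\mu'+\beta_P,
\end{equation}
with $\beta_P=4N(N+1)[\,|P^\perp z|^2K_2]\ge0$. In particular,
\begin{equation}\label{lip}
-\gamma\le\ell'\le k,
\end{equation}
and $\ell(0,x)\lesssim1$ by \eqref{eps}. Also $m(\sigma,x)\sim m(\sigma,y)$ when $|x-y|\lesssim r$. Summing over cubes of side $r$, we get
\begin{equation}\label{schur}
r^{-k}\int K_0(z)\,w(x,y)\,\rho(y)\,dy\lesssim1,\qquad w(x,y):=\frac1{m(x)}+\frac1{m(y)} .
\end{equation}

Fix a large integer $A=A(N)$. Let $\varphi_\xi(z)=e^{-|z|^2+i\xi\cdot z}$ and $g_\xi=[\varphi_\xi]$. Define
\[
\varpi_0=\la\xi\ra^{-2A},\qquad\varpi_1=\varpi_0+\frac{\la\xi\ra^{2-2A}}{2A-2},
\]
\[
q_j=\int|g_\xi|^2\varpi_j\,d\xi,\qquad F_P=\int|rP\nabla g_\xi|^2\varpi_0\,d\xi .
\]
The following quantities measure how far $\rho$ is from a uniform measure on a $k$-plane through $x$:
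\[
\delta_P^2=|\ell'|^2+\frac{\beta_P}m+\frac{F_P}{m^2},\qquad\delta_0=\min_P\delta_P,\qquad
\delta(\sigma)=\delta_0(\sigma)+\int_0^\infty e^{-l/4}\delta_0(\sigma-l)\,dl .
\]
The function $\delta$ is continuous, and for $\sigma\ge0$ we have
\begin{equation}\label{memory}
\delta\lesssim1,\qquad\int_0^\infty e^{-l/3}\delta(\sigma-l)\,dl\lesssim\delta(\sigma),\qquad\int_0^\sigma\delta^2\lesssim1+\int_0^\sigma\delta_0^2 .
\end{equation}
The first two bounds hold for $\sigma<0$ as well.

\begin{lemma}\label{flat}
(Comparison with a plane) Let $\psi_0=(3/\pi)^{k/2}e^{-3|z|^2}$, so that $\int_P\psi_0=1$. Then
\[
\Big|[\psi]-[\psi_0]\int_P\psi\Big|\lesssim m\,\delta_P\max_{j\le A+1}\big\|e^{2|z|^2}\nabla^j\psi\big\|_\infty .
\]
\end{lemma}

\begin{proof}
We may assume that $\int_P\psi=0$ and that the last factor equals $1$. Write $\psi(z)=\psi(Pz)e^{-2|P^\perp z|^2}+\psi_1(z)$. Then $|\psi_1|\lesssim|P^\perp z|e^{-|z|^2}$, so $|[\psi_1]|\lesssim(\beta_P\mu)^{1/2}\le m\delta_P$.

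Integrating in one variable at a time, we write $\psi|_P$ as the divergence of a field on $P$ whose derivatives up to order $A$ are $O(e^{-3|z|^2/2})$. Thus $\psi-\psi_1=\dv_P\Psi$ with $\|e^{|z|^2}\Psi\|_{H^A}\lesssim1$. By Fourier inversion, $\Psi=\int c(\xi)\varphi_\xi\,d\xi$ with $\int|c|^2\la\xi\ra^{2A}d\xi\lesssim1$. Therefore
\[
|[\dv_P\Psi]|=\Big|\int c(\xi)\cdot rP\nabla g_\xi\,d\xi\Big|\lesssim F_P^{1/2}\le m\delta_P .\qedhere
\]
\end{proof}

\begin{definition}
A \emph{symbol} is a smooth function $\psi$, even or odd, with $|\nabla^j\psi|\lesssim_j\la z\ra^{-2N-1-j}$ for all $j$. A \emph{signal} is a finite sum of products of quotients $[\psi]/m$, where the $\psi$ are symbols. It is even or odd if every product contains an even, respectively odd, number of odd symbols. We also allow products that involve $\Re\varphi_\xi$, $\Im\varphi_\xi$ or their derivatives, integrated against $\varpi_0$ or $\varpi_1$.
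\end{definition}

Since $\nabla K_0$ is an odd symbol, $r\nabla$ maps signals to signals and reverses the parity. All signals are bounded.

\begin{remark}
The $j$-th derivatives of $\varphi_\xi$ are of size $\la\xi\ra^j$. Below, a bound containing $\delta$ uses $A+C$ derivatives of one factor, and every other bound uses $C$ derivatives, with $C$ independent of $A$. We never extract more than one $\delta$ from a $\xi$-integral. Each integrand is therefore $O(\la\xi\ra^{A+C}\la\xi\ra^{2-2A})$, which is integrable for large $A$. We shall not mention these integrals again.
\end{remark}

\begin{lemma}\label{symb}
Let $\psi$ be a symbol.
\begin{itemize}
\item[(i)] $|[\psi]'|\lesssim m\delta$.
\item[(ii)] If $\psi$ is odd and $|x-y|\le r$, then $|[\psi]|\lesssim m(x)(\delta(x)+\delta(y))$ on the segment from $x$ to $y$.
\item[(iii)] There is a constant $c_*=c_*(N,k)\ge0$ such that $|q_1-c_*\mu^2|\lesssim m^2\delta$.
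\end{itemize}
\end{lemma}

\begin{proof}
A radial partition of unity gives $\psi=\int_0^\infty e^{-(2N+1)l}\psi_l(e^{-l}\cdot)\,dl$, where the $\psi_l$ are bounded in $C_c^\infty(B(0,2))$ and have the parity of $\psi$. Thus
\[
[\psi](\sigma)=\int_0^\infty e^{-(\gamma+1)l}[\psi_l](\sigma-l)\,dl,
\]
and $m(\sigma-l)\le e^{\gamma l}m(\sigma)$ by \eqref{lip}. So it suffices to prove (i) and (ii) for $\psi\in C_c^\infty(B(0,2))$, with $\delta_0$ in place of $\delta$.

Part (i) then follows from Lemma \ref{flat}, because $\int_PD\psi=0$ for every $P$.

For (ii), let $h=(y-x)/r$ and $0\le s\le1$, and let $P$ minimize $\delta_P(x)$. We have $[\psi](x+srh)=[\psi(\cdot+sh)](x)$. As $\psi$ is odd, $\int_P\psi(\cdot+sh)=O(|P^\perp h|)$. Lemma \ref{flat} gives
\[
|[\psi](x+srh)|\lesssim[\psi_0](x)\,|P^\perp h|+m\delta_0(x).
\]
Now apply Lemma \ref{flat} to $\nabla\psi_0(\cdot+h)$, whose integral over $P$ is $-6e^{-3|P^\perp h|^2}P^\perp h$. We find
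\[
[\psi_0](x)\,|P^\perp h|\lesssim|[\nabla\psi_0](y)|+m\delta_0(x)\lesssim m(\delta_0(y)+\delta_0(x)).
\]
The last step is Lemma \ref{flat} at the point $y$, for the odd kernel $\nabla\psi_0$.

For (iii), let $1\le l\le2$, and let $P$ minimize $\delta_P(\sigma-l)$. Lemma \ref{flat}, applied at $\sigma-l$ to $e^{kl}\varphi_\xi(e^l\cdot)$, gives
\[
g_\xi(\sigma)=[\psi_0](\sigma-l)\int_P\varphi_\xi+O\big(\la\xi\ra^{A+1}m\,\delta_0(\sigma-l)\big).
\]
The number $c_1=\int|\int_P\varphi_\xi|^2\varpi_1d\xi$ does not depend on $P$. Hence $q_1=c_1[\psi_0](\sigma-l)^2+O(m^2\delta_0(\sigma-l))$.

Next, with $c_2=1/\int_PK_1$, the radial symbol $\phi=e^{-kl}\psi_0(e^{-l}\cdot)-c_2K_1$ has zero integral over $P$. Hence $\phi=D\tilde\phi$, where
\[
\tilde\phi(z)=\int_0^1s^{k-1}\phi(sz)\,ds=-\int_1^\infty s^{k-1}\phi(sz)\,ds
\]
is a symbol. By (i) and \eqref{pde}, $[\psi_0](\sigma-l)=c_2[K_1]+O(m\delta)=\frac{c_2\gamma}{2N}\mu+O(m\delta)$. Averaging over $l\in[1,2]$ proves (iii).
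\end{proof}

\begin{lemma}\label{twopoint}
Odd signals are $O(\delta)$. If $F$ is an even signal, or if $F=\ell$, then for all $x,y$ and $h=(y-x)/r$,
\[
|F(x)-F(y)|\lesssim\min(|h|,|h|^{1/2})\,(\delta(x)+\delta(y)).
\]
\end{lemma}

\begin{proof}
The first claim is Lemma \ref{symb}(ii) with $x=y$. For $|h|\le1$, integrate the odd signal $r\nabla F$ along the segment and use Lemma \ref{symb}(ii).

Let $|h|>1$, and write $\delta_*=\delta(\cdot,x)+\delta(\cdot,y)$. Lemma \ref{symb}(i) gives $|F'|\lesssim\delta$. So for $l\ge\log|h|$,
\[
|F(\sigma,x)-F(\sigma,y)|\lesssim\int_0^l\delta_*(\sigma-s)\,ds+\delta_*(\sigma-l).
\]
Average over $\log|h|\le l\le\log|h|+1$ and use \eqref{memory}.
\end{proof}

With a small constant $\kappa=\kappa(N)>0$ and $q=\frac14(q_0+q_1)$, define
\begin{equation}\label{bH}
b=-r^2\nabla\ell+\kappa\,\frac{r^2\nabla q}{m^2},\qquad H=\nabla b .
\end{equation}
Then $b/r$ is an odd signal with exactly one odd factor in each product, and $H$ is an even signal. The first term of $b$ points away from the nearby mass. The second term is there to produce $F_P$ in the next estimate.

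\begin{proposition}\label{mono}
(Monotonicity formula) If $\kappa$ is small, there are $c,C>0$ such that for all $x$ and all $\sigma\ge0$,
\[
\int_0^\sigma\min_P\tr(PH)\ge\frac12\ell(\sigma)+c\int_0^\sigma\delta^2-C .
\]
\end{proposition}

\begin{proof}
By \eqref{pde},
\begin{equation}\label{logid}
-r^2\Delta_P\ell=\ell''+\gamma\ell'+|\ell'|^2+|rP\nabla\ell|^2+\beta_P/m .
\end{equation}
We claim that
\begin{equation}\label{qid}
r^2\Delta_Pq=F_P-q_1'+O(\mu\beta_P).
\end{equation}
Let $z_j=(x-y_j)/r$, $s=z_1+z_2$ and $h=z_1-z_2$. Then $q_j=r^{-2k}\iint\mathcal C_j\,\rho(y_1)\rho(y_2)$, where
\[
\mathcal C_j=e^{-(|s|^2+|h|^2)/2}\int e^{i\xi\cdot h}\varpi_j(\xi)\,d\xi .
\]
Clearly $\nabla_s\mathcal C_j=-s\,\mathcal C_j$. An integration by parts in $\xi$ gives $\nabla_h\mathcal C_0=-h\,\mathcal C_1$ and $\nabla_h\mathcal C_1=-h\,\mathcal C_2$, with $|\mathcal C_1|+|\mathcal C_2|\lesssim e^{-|z_1|^2-|z_2|^2}$. Therefore
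\begin{align*}
(\Delta_{P,s}-\Delta_{P,h})\mathcal C_0={}&\Delta_{P,s}(\mathcal C_0+\mathcal C_1)+(2k+s\cdot\nabla_s+h\cdot\nabla_h)\mathcal C_1\\
&+|P^\perp s|^2\mathcal C_1+|P^\perp h|^2\mathcal C_2 .
\end{align*}
Integrate against $r^{-2k}\rho(y_1)\rho(y_2)$. The left side gives $F_P$, because $\Delta_{P,s}-\Delta_{P,h}=P\nabla_{z_1}\cdot P\nabla_{z_2}$. Since $r\nabla_x=2\nabla_s$, the right side gives $r^2\Delta_Pq+q_1'+O(\mu\beta_P)$. This proves \eqref{qid}.

By Lemma \ref{symb}, $|r\nabla q|\lesssim m^2\delta$ and
\[
\frac{q_1'}{m^2}=\Big(\frac{q_1}{m^2}\Big)'+2c_*(1-e^{-\ell})^2\ell'+O(\delta|\ell'|).
\]
Put $Z=\ell'+\gamma\ell-\kappa q_1/m^2-2\kappa c_*\int_0^\ell(1-e^{-s})^2ds$. Then \eqref{logid} and \eqref{qid} give
\[
\tr(PH)=Z'+|\ell'|^2+|rP\nabla\ell|^2+\frac{\beta_P}m+\kappa\frac{F_P}{m^2}+\kappa\,O\Big(\frac{\beta_P}m+\delta|\ell'|+\delta|rP\nabla\ell|\Big).
\]
For small $\kappa$, the right side is at least $Z'+\kappa\delta_0^2-C\kappa^2\delta^2$, which does not depend on $P$. Also $Z\ge\frac12\ell-C$ and $Z(0)\le C$. Integrate in $\sigma$ and use the last bound in \eqref{memory}.
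\end{proof}

\section{Invariant set and construction of the multiplier}

We shall prove Proposition \ref{mult} for $\eta<\frac14$, with $C(N)\eta$ in place of $\eta$, which is enough. Let $\theta>0$ be small in terms of $N$ and $\eta$. In Sections 4 and 5 the constants may depend on $N$ and $\eta$, but not on $\theta$, $\epsilon$, $r_1$ or $u$.

Choose a smooth $\zeta:\R\to[0,1]$ which vanishes below $(N-k+1)(1-2\eta)$ and equals $1$ above $(N-k+1)(1-\eta)$. For each $(t,x)$, let the symmetric matrix $\Sigma$ and the number $\varrho$ solve, for $\sigma\ge0$,
\begin{equation}\label{ode}
\Sigma'=\theta\sym\big(\Sigma(I-\Sigma)H\big),\qquad \varrho'=\theta\,\zeta(\tr\Sigma),\qquad\Sigma(0)=\eta I,\qquad\varrho(0)=0 .
\end{equation}
With $\sigma_1=\log(1/r_1)$, define
\begin{equation}\label{defa}
\chi=e^{-\varrho},\qquad\Xi=\theta\chi\,\Sigma(I-\Sigma),\qquad a=\int_0^{\sigma_1}\Xi\,b\,d\sigma .
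\end{equation}
Thus $\sym(\Xi H)=\chi\Sigma'$. The matrix $\Sigma$ records the gradient produced so far, and $\chi$ switches the construction off once $\tr\Sigma$ is large enough.

\begin{lemma}\label{inv}
(Invariant set) The solution of \eqref{ode} is global and $0<\Sigma<I$. Moreover,
\begin{equation}\label{square}
\int_0^\infty\chi\,\delta^2\,d\sigma\lesssim\theta^{-1}\qquad\text{at every }(t,x).
\end{equation}
There is $L=L(N,\eta,\theta)$ such that $\chi(\sigma_1,x)\le\eta$ whenever $\rho(B(x,r))\ge L\epsilon r^k$ for some $r\in[r_1,1]$.
\end{lemma}

\begin{proof}
The eigenvalues $\lambda_1\le\dots\le\lambda_N$ of $\Sigma$ are locally Lipschitz in $\sigma$. For almost every $\sigma$ there is an orthonormal eigenbasis $(e_j)$ with
\[
\lambda_j'=e_j\cdot\Sigma'e_j=\theta\lambda_j(1-\lambda_j)\,e_j\cdot He_j .
\]
Since $H$ is bounded, the $\lambda_j$ stay in $(0,1)$.

Let $Y=\sum_{j\le k}\log\frac{\lambda_j}{1-\lambda_j}$. Then $Y'=\theta\tr(PH)$, where $P$ is spanned by $e_1,\dots,e_k$. By Proposition \ref{mono},
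\[
Y(\sigma)\ge k\log\eta+\theta\Big(\frac12\ell(\sigma)+c\int_0^\sigma\delta^2-C\Big).
\]
If $Y\ge k\log(1/\eta)$, then $\lambda_k\ge1-\eta$, and so $\tr\Sigma\ge(N-k+1)(1-\eta)$. Hence there is $C_1=C_1(N,\eta)$ such that
\begin{equation}\label{trap}
\ell(\sigma)+\int_0^\sigma\delta^2\ge\frac{C_1}\theta\quad\Longrightarrow\quad\varrho'(\sigma)=\theta .
\end{equation}
Once $\int_0^\sigma\delta^2$ has reached $C_1/\theta$, the function $\chi$ decays like $e^{-\theta\sigma}$. Since $\delta\lesssim1$, this proves \eqref{square}.

Finally, $\rho(B(x,r))\ge L\epsilon r^k$ implies $\ell(\sigma,x)\ge\log(2^{-N}L)$. Recall that $\ell(0)\lesssim1$ and $\ell'\le k$. For large $L$ we get $\ell\ge C_1/\theta$ on a subinterval of $[0,\sigma]$ of length $\theta^{-1}\log(1/\eta)$. Now use \eqref{trap}.
\end{proof}

Write $\mathbf y=(\Sigma,\varrho)$ and $\omega=\chi\delta$. A derivative or a difference $X$ of $\mathbf y$ satisfies $X(0)=0$ and $|X'|\le C\theta(|X|+s_X)$. Here the source $s_X$ is the corresponding derivative or difference of $H$, plus products of lower order derivatives of $\mathbf y$ and $H$. For small $\theta$, Gronwall's inequality gives
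\begin{equation}\label{gron}
|X(\sigma)|\lesssim\theta\int_0^\sigma e^{l/10}s_X(\sigma-l)\,dl .
\end{equation}

\begin{lemma}\label{reg}
We have $|r^j\nabla^j\mathbf y|\lesssim\theta$ for $1\le j\le3$, and $|r\nabla\Xi|\lesssim\theta^2\omega$. Also $\chi(x)\sim\chi(y)$ for $|x-y|\le r$. If $F$ is an even signal or a constant, then for all $x,y$ and $h=(y-x)/r$,
\begin{align}
|\Xi F(x)-\Xi F(y)|&\lesssim\theta|h|\,(\omega(x)+\omega(y)),\label{tp1}\\
\Big|\frac{\Xi F}m(x)-\frac{\Xi F}m(y)\Big|&\lesssim\theta|h|\,w(x,y)\,(\omega(x)+\omega(y)).\label{tp2}
\end{align}
\end{lemma}

\begin{proof}
At $\sigma-l$ we have $|\nabla^jH|\lesssim(re^l)^{-j}$ and $|\nabla H|\lesssim(re^l)^{-1}\delta(\sigma-l)$. So \eqref{gron} and \eqref{memory} give the derivative bounds, together with $|r\nabla\mathbf y|\lesssim\theta\delta$. In the same way, Lemma \ref{twopoint} gives
\[
|\mathbf y(x)-\mathbf y(y)|\lesssim\theta\min(|h|,|h|^{1/2})\,(\delta(x)+\delta(y)).
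\]
Since $0\le\varrho'\le\theta$, going back to $\max(\sigma-\log\la h\ra,0)$ shows that $|\varrho(x)-\varrho(y)|\le\theta\log\la h\ra+C$. Thus $\chi(y)\lesssim\la h\ra^{1/2}\chi(x)$. These bounds and Lemma \ref{twopoint} give \eqref{tp1}. For \eqref{tp2}, use in addition $|m(x)^{-1}-m(y)^{-1}|\le w(x,y)|\ell(x)-\ell(y)|$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{mult}, parts (a) and (b).}
By the continuity equation, the averages $[\psi]$ and their spatial derivatives are bounded and $C^1$ in time, uniformly for $0\le\sigma\le\sigma_1$. As $m\ge\epsilon$, it follows that $a\in C^1(J;W^{3,\infty})$. Also $|a|\lesssim\theta$, because $|b|\lesssim r$. Put
\begin{equation}\label{U}
U(\sigma)=\eta I+\int_0^\sigma\chi\Sigma'=\chi(\sigma)\Sigma(\sigma)+\int_0^\sigma(-\chi')\Sigma .
\end{equation}
This is a convex combination of values of $\Sigma$, so $0\le U\le I$. Since $|\nabla\Xi||b|\lesssim\theta^2\chi\delta^2$, \eqref{square} gives
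\[
\sym\nabla a=U(\sigma_1)-\eta I+O(\theta),
\]
which proves (a). Wherever $\chi'\ne0$ we have $\tr\Sigma\ge(N-k+1)(1-2\eta)$. Hence
\[
\tr U(\sigma_1)\ge(1-\chi(\sigma_1))(N-k+1)(1-2\eta),
\]
and (b) follows from Lemma \ref{inv}.\hfill$\Box$

\section{Error estimates}

Time is again fixed. For small $\theta$, parts (c) and (d) of Proposition \ref{mult} follow from Propositions \ref{disp} and \ref{transp} below.

\begin{proposition}\label{disp}
(The dispersive term) $\left|\int\rho\,\Delta\dv a\right|\lesssim\theta\|\nabla u\|_2^2$.
\end{proposition}

\begin{proof}
Let $f=|u|$, $f_r=e^{r^2\Delta}f>0$, and
\[
\Phi=r^{-1}|f-f_r|+r|\nabla^2f_r|+r|\nabla f_r|^2/f_r .
\]
For $0<g\in H^2$ we have $\int|\nabla g|^4/g^2\lesssim\int|\nabla^2g|^2$ (cf.\ \cite{LV}). To see this, write the left side as $-\int|\nabla g|^2\nabla g\cdot\nabla(1/g)$ and integrate by parts, after adding a small constant to $g$. With Plancherel's theorem we obtain
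\begin{equation}\label{LP}
\int_\R\int\Phi^2\,dx\,d\sigma\lesssim\|\nabla f\|_2^2\le\|\nabla u\|_2^2 .
\end{equation}
Now $\rho=f_r^2+(f+f_r)(f-f_r)$ and $|\nabla^2f_r^2|\lesssim f_r\Phi/r$. So for $\phi\in W^{2,\infty}$,
\begin{equation}\label{test}
\Big|\int\rho\,\nabla^2\phi\Big|\lesssim r^{-1}\int(f+f_r)\,\Phi\,(|\phi|+r^2|\nabla^2\phi|).
\end{equation}

Write $\mathsf Ag(x)=\int K_0(z)g(y)dy$, and put $\fd=r(\mathsf A(\Phi^2)/\mathsf A\rho)^{1/2}$. Let $\tilde r\le r$. On a cube $Q$ of side $r$ we have $\int_Q(f^2+f_{\tilde r}^2)\lesssim\inf_Q\mathsf A\rho$, and $\fd$ is comparable to a constant. Hence $\mathsf A(f_r^2)\lesssim\mathsf A\rho$ and
\begin{equation}\label{dL2}
\|(f+f_{\tilde r})\,\fd/r\|_2\lesssim\|\Phi\|_2 .
\end{equation}

Let $\psi$ be $K_0$ or a symbol. By \eqref{test} and the Cauchy--Schwarz inequality, $|[\nabla^j\psi]|\lesssim\mu\fd$ for $j\ge2$. For $j=1$, we split $\rho$ in the same way and use $rf_r|\nabla f_r|\le f_r^{3/2}(r\Phi)^{1/2}$. H\"older's inequality gives $|[\nabla\psi]|\lesssim\mu\min(1,\fd^{1/2}+\fd)\lesssim\mu\fd^{1/2}$.

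By \eqref{bH}, each term of $b$ contains a differentiated average. Each term of $\nabla^jH$ contains an average differentiated at least twice, or two averages differentiated once. Therefore
\[
|b|\lesssim r\min(1,\fd^{1/2}),\qquad|r^j\nabla^jH|\lesssim\min(1,\fd)\quad(0\le j\le3).
\]
Put $\bar\fd(\sigma)=\fd(\sigma)+\int_0^\infty e^{-5l/4}\fd(\sigma-l)\,dl$. From \eqref{gron} and the Cauchy--Schwarz inequality we get first $|r\nabla\mathbf y|^2\lesssim\bar\fd$, and then $|r^j\nabla^j\mathbf y|\lesssim\bar\fd$ for $j=2,3$. So $\phi=\dv(\Xi b)$ satisfies $|\phi|+r^2|\nabla^2\phi|\lesssim\theta\bar\fd$.

By \eqref{dL2} at the scale $re^l$, we have $\|(f+f_r)\fd(\sigma-l)/r\|_2\lesssim e^l\|\Phi(\sigma-l)\|_2$. Thus \eqref{test} yields
\[
\Big|\int\rho\,\Delta\dv(\Xi b)\Big|\lesssim\theta\|\Phi(\sigma)\|_2\Big(\|\Phi(\sigma)\|_2+\int_0^\infty e^{-l/4}\|\Phi(\sigma-l)\|_2\,dl\Big).
\]
Integrate in $\sigma$ and use \eqref{LP}.
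\end{proof}

In the rest of this section, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\rho\,dx)$. Let $(\mathcal D_n)_{n\in\mathbb Z}$ be a dyadic grid, the cubes of $\mathcal D_n$ having side $2^{-n}$. Let $v_n$ be the conditional expectation of $v$ on $\mathcal D_n$ with respect to $\rho\,dx$, and put
\[
d_n=v_{n+1}-v_n,\qquad e_n=\sum_{j\ge0}2^{-j}|d_{n+j}|,\qquad\Lambda_n(x,y)=|v_n(x)-v_n(y)|+e_n(y).
\]
Then $v-v_n=\sum_{j\ge n}d_j$ and $\sum\|e_n\|^2\lesssim\sum\|d_n\|^2\le\|v\|^2$. Also $\|\sup_n|v_n|\|\le2\|v\|$ by Doob's inequality.

Each $d_j$ has mean zero on the cubes of $\mathcal D_j$, and this gives a cancellation rule. Let $G$ and $\Theta\ge0$ be functions. Suppose that on every $Q\in\mathcal D_{n+j}$, $j\ge0$, the function $G$ differs pointwise from a constant by at most $2^{-j}\Theta$. Then
\begin{equation}\label{cancel}
|(v-v_n,G)|\le(e_n,\Theta).
\end{equation}
Finally, with $r=2^{-n}$, define
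\[
\Gamma_n(x)^2=\frac{r^{-k}}{m(x)}\int K_1(z)\,\Lambda_n(x,y)^2\rho(y)\,dy .
\]

\begin{lemma}\label{grid}
The grid can be chosen so that $\sum_n\|\Gamma_n\|^2\lesssim\|v\|^2$.
\end{lemma}

\begin{proof}
By \eqref{schur}, the term $e_n(y)$ contributes $O(\|e_n\|^2)$ to $\|\Gamma_n\|^2$. For the other term, let $\mathcal D_n$ be the standard grid translated by $\sum_{j>n}2^{-j}\varepsilon_j$, with independent $\varepsilon_j$ uniform in $\{0,1\}^N$.

Consider a pair $x,y$ with $2^j\le\la z\ra<2^{j+1}$. Conditionally on $\mathcal D_n$, the two points lie in one cube $Q\in\mathcal D_{n-j-j_0}$ with probability at least $\frac12$, if $j_0=j_0(N)$ is large. In that case $m(x)\gtrsim r^{-k}2^{-2Nj}\rho(Q)$. So the expected contribution of these pairs to $\|\Gamma_n\|^2$ is at most a constant times
\[
2^{-2j}\,\mathbb E\sum_Q\frac1{\rho(Q)}\iint_{Q\times Q}|v_n(x)-v_n(y)|^2\rho(x)\rho(y)=2^{1-2j}\,\mathbb E\|v_n-v_{n-j-j_0}\|^2 .
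\]
The sum over $n$ is at most $2^{1-2j}(j+j_0)\|v\|^2$, which is summable in $j$. Choose a grid for which the total does not exceed its expectation.
\end{proof}

\begin{proposition}\label{transp}
(The transport term) $\big(v,(\partial_t+v\cdot\nabla)a\big)\le(1+C\theta^{1/2})\|v\|^2$.
\end{proposition}

\begin{proof}
Use the grid of Lemma \ref{grid}. For $\sigma\ge0$, let $n=n(\sigma)\ge0$ be such that the cubes of $\mathcal D_n$ have diameter in $(r/2,r]$. Write $\tilde v=v-v_n$. On each cube of $\mathcal D_n$, the operator $\fD=\partial_t+v_n\cdot\nabla$ has constant coefficients. Put $\mathcal E=\fD(\Xi b)$.

{\bf Step 1: bounds for $\mathcal E$.} Fix $x$, and freeze $v_n=v_n(x)$ in $\fD$. By the continuity equation,
\begin{equation}\label{Dpsi}
r\,\fD[\psi]=r^{-k}\int\nabla\psi(z)\cdot(v_n(x)-v(y))\,\rho(y)\,dy .
\end{equation}
Let $\psi$ be $K_0$ or a symbol. Write $v_n(x)-v(y)=v_n(x)-v_n(y)-\tilde v(y)$, and apply \eqref{cancel} to the last term. Since $\la z\ra^{-2N-1}=(K_0K_1)^{1/2}$, the Cauchy--Schwarz inequality bounds \eqref{Dpsi} by $Cm\Gamma_n(x)$, throughout the cube of $x$. Thus $|r\fD F|\lesssim\Gamma_n(x)$ there, for every signal $F$.

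At an earlier scale $\sigma-l\ge0$, with $n'=n(\sigma-l)$, the same argument gives $|re^l\fD F(\sigma-l)|\lesssim\Gamma_{n'}(x)+|v_n-v_{n'}|(x)$. Define
\[
G_n=\sum_{0\le n'\le n}2^{(n'-n)/2}\big(\Gamma_{n'}+|v_n-v_{n'}|\big),\qquad\text{so that}\quad\sum_n\|G_n\|^2\lesssim\|v\|^2 .
\]
Then $|re^l\fD F(\sigma-l)|\lesssim e^{l/2}G_n(x)$. By \eqref{gron}, $|r\fD\mathbf y|+|r^2\nabla\fD\mathbf y|\lesssim\theta G_n(x)$. Consequently, on the cube of $x$,
\begin{equation}\label{Eb}
|\mathcal E|+r|\nabla\mathcal E|\lesssim\theta G_n(x).
\end{equation}

{\bf Step 2: splitting.} We have $(\partial_t+v\cdot\nabla)(\Xi b)=\Xi H\tilde v+\mathcal E+O(\theta^2\chi\delta^2|\tilde v|)$. By \eqref{square} and Doob's inequality,
\[
\big(v,(\partial_t+v\cdot\nabla)a\big)=\int_0^{\sigma_1}(I_1+I_2+I_3+I_4)\,d\sigma+O(\theta\|v\|^2),
\]
where
\[
I_1=(\tilde v,\Xi H\tilde v),\qquad I_2=(v_n,\Xi H\tilde v),\qquad I_3=(\tilde v,\mathcal E),\qquad I_4=(v_n,\mathcal E).
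\]
The same two facts give
\begin{equation}\label{carl}
\int_0^{\sigma_1}\|\omega v_n\|^2\,d\sigma\lesssim\theta^{-1}\|v\|^2 .
\end{equation}

{\bf Step 3: the main term.} Let $U_j$ be the integral of $\chi\Sigma'$ over $\{0\le\sigma\le\sigma_1:n(\sigma)\le j\}$. By \eqref{U}, $U_j\le I$. By Lemma \ref{reg}, $|\nabla U_j|\lesssim\theta2^j$. Since $\sym(\Xi H)=\chi\Sigma'$,
\[
\int_0^{\sigma_1}I_1\,d\sigma=\sum_{j\ge0}(d_j,U_jd_j)+2\sum_{0\le j<j'}(d_j,U_jd_{j'}).
\]
The first sum is at most $\|v\|^2$. On a cube of $\mathcal D_{j'}$, the function $d_j$ is constant and $d_{j'}$ has mean zero. So $|(d_j,U_jd_{j'})|\lesssim\theta2^{j-j'}\|d_j\|\|d_{j'}\|$, and the second sum is $O(\theta\|v\|^2)$.

{\bf Step 4: the terms $I_2$ and $I_3$.} On each subcube, compare $\Xi H$ with its value at a point of the closure where $\delta$ is smallest. Then \eqref{tp1} and \eqref{cancel} give $|I_2|\lesssim\theta\|e_n\|\|\omega v_n\|$. By \eqref{Eb} and \eqref{cancel}, $|I_3|\lesssim\theta\|e_n\|\|G_n\|$.

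{\bf Step 5: the term $I_4$.} Expand $\mathcal E$ by the Leibniz rule. Each product in $b/r$ has one odd factor $[\psi]$. If $\fD$ falls on anything else, that factor survives and the term is $O(\theta\omega G_n)$. Such terms contribute $O(\theta\|\omega v_n\|\|G_n\|)$ to $I_4$.

If $\fD$ falls on the odd factor, we use \eqref{Dpsi}. Componentwise, the contribution has the form
\[
I_*=r^{-k}\iint W(x)\,\mathcal K(z)\,(v_n(x)-v(y))\,\rho(x)\rho(y).
\]
Here $\mathcal K$ is an even symbol with $|\mathcal K|+|\nabla\mathcal K|\lesssim K_1$, and $W$ is a component of $m^{-1}F\,\Xi^Tv_n$, with $F$ an even signal or a constant. Since $\mathcal K$ is even,
\[
I_*=\frac{r^{-k}}2\iint(W(x)-W(y))\,\mathcal K(z)\,(v_n(x)-v_n(y))\,\rho(x)\rho(y)-(\tilde v,G),
\]
where $G(y)=r^{-k}\int\mathcal K(\frac{x-y}r)W(x)\rho(x)\,dx$.

Let $y$ lie in a cube of $\mathcal D_{n+j}$, and let $y'$ minimize $\delta$ on its closure. Then
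\begin{align*}
G(y)-G(y')={}&r^{-k}\int(W(x)-W(y))\Big(\mathcal K\big(\tfrac{x-y}r\big)-\mathcal K\big(\tfrac{x-y'}r\big)\Big)\rho(x)\,dx\\
&+W(y)\big([\mathcal K](y)-[\mathcal K](y')\big).
\end{align*}
By Lemma \ref{symb}(ii), applied to $\nabla\mathcal K$, the last term is $O(2^{-j}\theta\,\omega|v_n|(y))$. So \eqref{cancel} gives
\[
|I_*|\lesssim r^{-k}\iint K_1(z)\,|W(x)-W(y)|\,\Lambda_n(x,y)\,\rho(x)\rho(y)+\theta\|e_n\|\|\omega v_n\| .
\]

To estimate $W(x)-W(y)$, we factor out $v_n$ at whichever of the two points has the larger $\omega$. By \eqref{tp2},
\[
|W(x)-W(y)|\lesssim\theta\,w(x,y)\Big(\Lambda_n(x,y)+|z|\big(\omega|v_n|(x)+\omega|v_n|(y)\big)\Big).
\]
By symmetry and \eqref{schur},
\[
r^{-k}\iint K_1w\,\Lambda_n^2\,\rho\rho\lesssim\|\Gamma_n\|^2+\|e_n\|^2,\qquad
r^{-k}\iint K_1|z|^2w\,|\omega v_n|^2(x)\,\rho\rho\lesssim\|\omega v_n\|^2 .
\]
The Cauchy--Schwarz inequality now bounds $I_*$. Together with Step 4, we obtain
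\[
|I_2|+|I_3|+|I_4|\lesssim\theta\big(\|G_n\|+\|e_n\|\big)\big(\|G_n\|+\|e_n\|+\|\omega v_n\|\big).
\]
By \eqref{carl}, the integral of the right side in $\sigma$ is $O(\theta^{1/2}\|v\|^2)$.
\end{proof}

Fixing $\theta=\theta(N,\eta)$ small completes the proof of Proposition \ref{mult}.

\section{Blow-up rate}

From now on $k$ and $\alpha$ are given by \eqref{kalpha}, and the constants depend only on $N$ and $p$. The theorem rests on the following a priori estimate.

\begin{theorem}\label{apriori}
There is $c_0=c_0(N,p)>0$ with the following property. Let $u$ be a solution on a compact interval $J$. Let $0<\lambda\le R$ and $\fm_0>0$ satisfy
\begin{equation}\label{cond}
\sup_{t\in J,\ x\in\R^N}\int_{B(x,R)}|u(t)|^2\le\fm_0,\qquad\fm_0\,\lambda^{k-2s_c}\le c_0R^k .
\end{equation}
Then, for every real Lipschitz function $\phi$ vanishing at the endpoints of $J$,
\begin{equation}\label{main}
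\int_J\phi^2\|\nabla u\|_2^2\,dt\lesssim R^2M[u]\int_J\dot\phi^2\,dt+\Big(E[u]_++\frac{M[u]}{\lambda^2}\Big)\int_J\phi^2\,dt .
\end{equation}
\end{theorem}

\begin{proof}
The statement is invariant under scaling, so we take $R=1$, and we may assume $u\ne0$. Let $a$ be given by Proposition \ref{mult}, with $\epsilon=\fm_0$ and $r_1<\lambda$. Let $\mathcal B_t$ be the set of $x$ such that $\rho(t,B(x,r))<L\fm_0r^k$ for all $r\in[r_1,1]$. Lemma \ref{virial}, Proposition \ref{mult} and \eqref{madelung} give
\[
\frac{d\mathcal M}{dt}\le(4+5\eta)\|\nabla u\|_2^2-\frac{2(p-1)}{p+1}(N-k+1-\eta)\|u\|_{p+1}^{p+1}+C\int_{\mathcal B_t}|u|^{p+1}.
\]
By conservation of energy, $\frac2{p+1}\|u\|_{p+1}^{p+1}=\|\nabla u\|_2^2-2E[u]$. Moreover,
\[
(p-1)(N-k+1)-4=(p-1)\big(2s_c-(k-1)\big)>0 .
\]
So we can fix $\eta=\eta(N,p)$, and with it $L$, such that for some $c>0$,
\begin{equation}\label{coer}
\frac{d\mathcal M}{dt}\le-2c\|\nabla u\|_2^2+CE[u]_++C\int_{\mathcal B_t}|u|^{p+1}.
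\end{equation}

We estimate the last term by Hedberg's argument \cite{Hed}. Put $\varepsilon=(Lc_0)^{1/2}$, and let $g$ be the Hardy--Littlewood maximal function of $|\nabla u|$. Let $x\in\mathcal B_t$ and $r_1\le r\le\lambda$. By \eqref{cond} and $N-2s_c=\frac4{p-1}$, the mean of $|u|$ over $B(x,r)$ is $O(\varepsilon r^{-2/(p-1)})$. Hence, for almost every such $x$,
\[
|u(x)|\le C_0\big(r\,g(x)+\varepsilon r^{-\frac2{p-1}}\big),\qquad r_1\le r\le\lambda .
\]
Where $u(x)\neq0$, define $r$ by $|u(x)|=2C_0\varepsilon r^{-2/(p-1)}$. There are three cases.
\begin{itemize}
\item If $r_1\le r\le\lambda$, then $|u|\le2C_0rg$, and so $|u|^{p+1}\lesssim\varepsilon^{p-1}g^2$.
\item If $r>\lambda$, then $|u|^{p+1}\lesssim\varepsilon^{p-1}\lambda^{-2}|u|^2$.
\item If $r<r_1$, then $|u|>2C_0\varepsilon r_1^{-2/(p-1)}$. Since $u(J)$ is compact in $L^{p+1}$, the integral of $|u|^{p+1}$ over this set tends to $0$ as $r_1\to0$, uniformly on $J$.
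\end{itemize}
Choose first $c_0$ and then $r_1$ small. By the maximal theorem, \eqref{coer} becomes
\[
\frac{d\mathcal M}{dt}\le-c\|\nabla u\|_2^2+C\big(E[u]_++\lambda^{-2}M[u]\big).
\]
On the other hand, $|\mathcal M|\le2M[u]^{1/2}\|\nabla u\|_2$, because $|a|\le1$. Therefore
\[
-\int_J\phi^2\frac{d\mathcal M}{dt}\,dt=2\int_J\phi\dot\phi\,\mathcal M\,dt\le\frac c2\int_J\phi^2\|\nabla u\|_2^2\,dt+CM[u]\int_J\dot\phi^2\,dt ,
\]
and \eqref{main} follows.
\end{proof}

\noindent{\bf The Proof of Theorem \ref{th1}.}
We may assume $u\ne0$. Fix $\fm_0>0$. For small $\tau>0$, let $J=[T-3\tau,T-\tau/2]$ and
\[
R=(\fm_0/c_0)^{\frac1{k(1+\alpha)}}\,\tau^{\frac\alpha{1+\alpha}},\qquad\lambda=\tau/R .
\]
Since $k-2s_c=k\alpha$, the second condition in \eqref{cond} holds with equality. Since $\alpha<1$, we have $\lambda\le R$ for small $\tau$. Take $0\le\phi\le1$ equal to $1$ on $[T-2\tau,T-\tau]$, with $|\dot\phi|\le2/\tau$. Whenever the first condition in \eqref{cond} holds, \eqref{main} gives
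\begin{equation}\label{block}
\tau\int_{T-2\tau}^{T-\tau}\|\nabla u\|_2^2\,dt\lesssim M[u]\,\fm_0^{\frac2{k(1+\alpha)}}\,\tau^{\frac{2\alpha}{1+\alpha}}+E[u]_+\tau^2 .
\end{equation}
That condition always holds for $\fm_0=M[u]$. This proves (i).

Now let $2s_c$ be a non-integer, so that $\alpha>0$. By \eqref{block}, $\int_{T-2\tau}^{T-\tau}\|\nabla u\|_2\,dt=O(\tau^{\alpha/(1+\alpha)})$. Hence $\|\nabla u\|_2$ is integrable up to $T$. For bounded Lipschitz $\psi$, the continuity equation gives
\[
\Big|\int\psi\,(\rho(t')-\rho(t))\Big|\le2\|\nabla\psi\|_\infty M[u]^{1/2}\int_t^{t'}\|\nabla u\|_2\,ds .
\]
So $\rho(t)\,dx$ converges to a finite measure $\nu_T$ in the bounded Lipschitz distance.

Let $\fm_0>\fm$. There is $R_0>0$ with $\sup_x\nu_T(B(x,2R_0))<\fm_0$. Then $\sup_x\rho(t,B(x,R_0))\le\fm_0$ for $t$ close to $T$. Since $R\to0$ as $\tau\to0$, estimate \eqref{block} holds with this $\fm_0$ for all small $\tau$. Sum it over $\tau=2^{-j}(T-t)$, $j\ge1$. Letting $t\to T$ and then $\fm_0\downarrow\fm$ proves (ii).

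Finally, let $N\ge2$ and $3<p<5$. Then $N-2<2s_c<N-1$, so $k=N-1$ and
\[
\alpha=\frac1{N-1}\Big(\frac4{p-1}-1\Big)=\alpha_{\rm rad}.
\]
For $N=2,3$ we also have $s_c<1$, so the solutions \eqref{ring} of \cite{MRS} exist. For them the upper limits in (i) and (ii) are positive. This proves (iii).\hfill$\Box$

\end{document}
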